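\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}

\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\numberwithin{equation}{section}

\begin{document}
\title{Matrix pencils and two-row Kronecker coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a subtraction-free rule for the Kronecker coefficient $g(\lambda,\mu,\nu)$, where $\lambda$ and $\mu$ are arbitrary partitions and $\nu$ has at most two rows or at most two columns. Equivalently, we obtain a positive branching rule from $GL_{2n}$ to $GL_2\times GL_n$ which needs no stable range. In particular these coefficients are in $\#{\rm P}$. The rule comes from an explicit decomposition of each multiplicity space into tensor products of the $SL_2$-modules $S^r(S^P\C^2)$, which we prove using Gelfand--Tsetlin coordinates on pencils of matrices.
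\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Many branching multiplicities for the classical groups have a positive formula in a stable range and an alternating one outside it (see \cite{HTW}). Kwon \cite{Kw} took up the problem of removing the range without introducing cancellation, and solved it for tensor products and for a Levi subalgebra in types $B$ and $C$. Positive rules for all highest weights are also known for the restrictions from $GL_n$ to $Sp_n$ and $O_n$ (see \cite{JK} and the references there). In each of these cases the subgroup is a Levi subgroup or a symmetric subgroup.

We study the same problem for a subgroup of a different kind, the image of $GL(E)\times GL(V)$ in $GL(E\otimes V)$. The multiplicities in
\begin{equation}\label{eq:kron}
S_\lambda(E\otimes V)\simeq\bigoplus_{\mu,\nu}\big(S_\nu(E)\otimes S_\mu(V)\big)^{\oplus g(\lambda,\mu,\nu)}
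\end{equation}
are the \emph{Kronecker coefficients}, that is, the tensor product multiplicities of the symmetric groups. Finding a positive rule for them is a problem that goes back to Murnaghan \cite{Mu}; it is Problem 10 in Stanley's list \cite{St}.

The first nontrivial case is $\dim E=2$, where $\nu=(d-r,r)$ has two rows. In terms of Littlewood--Richardson coefficients,
\begin{equation}\label{eq:diff}
g(\lambda,\mu,(d-r,r))=\sum_{|\alpha|=r}\sum_\beta c^\lambda_{\alpha\beta}c^\mu_{\alpha\beta}-\sum_{|\alpha|=r-1}\sum_\beta c^\lambda_{\alpha\beta}c^\mu_{\alpha\beta}
\end{equation}
(see \cite{PP}). To our knowledge, the subtraction in (\ref{eq:diff}) has been removed only under further assumptions. This has been done when a second partition has two rows \cite{RW,Ro,BMS}, when $\lambda_1\geq 2r-1$ \cite{BO}, and when $\lambda=\mu$ is a rectangle \cite{PPS}. Blasiak's rule \cite{Bl} covers the case where one partition is a hook. For rectangles, the nonnegativity of (\ref{eq:diff}) is already the unimodality of the Gaussian polynomials, whose combinatorial proof is due to O'Hara \cite{O}.

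\subsection{Fermionic formula and Kronecker coefficients}
Let $E=\C^2$, and let $\lambda,\mu$ be partitions of $d$ with at most $n$ rows. We collect the two-row coefficients in the $SL(E)$-module
\[
M(\lambda,\mu)=\bigoplus_{0\leq r\leq d/2}\big(S^{d-2r}E\big)^{\oplus g(\lambda,\mu,(d-r,r))}.
\]
Our main result (Theorem \ref{main}) is the decomposition
\begin{equation}\label{eq:intro}
M(\lambda,\mu)\simeq\bigoplus_{m}\ \bigotimes_{k=1}^n\ \bigotimes_{t}S^{r_k(t)}\big(S^{P_k(t)}E\big).
\end{equation}
Here $m$ runs over certain triangular arrays of integers, $t$ runs over the distinct entries in the $k$-th row of $m$, $r_k(t)$ is the multiplicity of $t$ in that row, and $P_k$ is an explicit piecewise linear function.

O'Hara's identity and the Clebsch--Gordan rule decompose each summand of (\ref{eq:intro}) without signs. Hence $g(\lambda,\mu,\nu)$ counts explicit combinatorial objects whenever $\nu$ has two rows or two columns, with no condition on $\lambda$ and $\mu$ (Theorem \ref{rule}). This last step uses marked trees in the manner of Pak, Panova and Swanson \cite{PPS}.

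The closest earlier result that we know is due to Kirillov \cite{Ki2}. He gave a formula of the same general shape as (\ref{eq:intro}) for the specialization $(s_\lambda * s_\mu)(q,q^2,\ldots,q^{N-1})$ of an internal product, in the stable range $N\geq\ell(\lambda)+\ell(\mu)$. The two-row coefficients correspond to $N=3$, so they lie outside this range unless $\ell(\lambda)+\ell(\mu)\leq 3$. We do not use his formula, and we have not compared the two sums term by term.

\subsection{Pencils of matrices}
The module $M(\lambda,\mu)$ is a space of polynomial functions on pencils of $n\times n$ matrices. We expand such a function in coordinates given by the roots of the corner minors and by dual torus variables. Its leading coefficients turn out to be symmetric polynomials in the roots, of degrees $P_k(t)$, and this bounds the left side of (\ref{eq:intro}) by the right side. The Kirillov--Reshetikhin formula then shows that the bound is attained on every fibre of the determinant.

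Several ingredients come from earlier work. The coordinates, the Hessenberg section and the torus action are those of Kostant and Wallach \cite{KW}. The filtration by leading terms is modelled on the monopole filtration of a Coulomb branch \cite{CHZ,BFN}. Bounding a multiplicity space by symmetric polynomials with vanishing conditions, and then counting, is the method of Feigin--Stoyanovsky \cite{FS} and Ardonne--Kedem \cite{AK}. The proofs below rely only on standard facts and on the three theorems quoted in Section \ref{sec:prelim}. The method does not reach partitions $\nu$ with three rows, since the corner minors then define plane curves and no longer have roots.

\subsection{Organization}
Section \ref{sec:prelim} fixes notation and states the results that we quote. Section \ref{sec:model} introduces configurations and states the main theorem. Section \ref{sec:rule} derives the rule for Kronecker coefficients and its version for Lie superalgebras. Section \ref{sec:proof} contains the proof of the main theorem.

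\section{Preliminary}\label{sec:prelim}

\subsection{Notation}
We work over $\C$ and fix $n\geq 2$. For a partition $\lambda$ with at most $n$ rows, we put $\lambda_{n+1}=0$ and write $V(\lambda)$ for the irreducible $SL_n$-module with highest weight $\lambda$. The characters $\omega_k$ $(0\leq k\leq n)$ and $\alpha_k$ $(1\leq k<n)$ of the diagonal torus of $GL_n$ are given by $\omega_k(s)=s_1\cdots s_k$ and $\alpha_k(s)=s_k/s_{k+1}$. We write $W_0$ for the zero weight space of an $SL_n$-module $W$, and put
\[
D(\lambda,\mu)=\dim\big(V(\lambda)^*\otimes V(\mu)\big)_0 .
\]

Let $E=\C^2$, with the skew form $[z,p]=z_1p_2-z_2p_1$. We put $S^PE=0$ for $P<0$. The character of $S^r(S^PE)$ is the Gaussian polynomial $\qb{P+r}{r}$, normalized to be invariant under $q\mapsto q^{-1}$. In particular $S^r(S^PE)\simeq S^P(S^rE)$. Also $E^*\simeq E$ as $SL(E)$-modules.

\subsection{Pencils}
A \emph{pencil} is a linear map $X:E\rightarrow{\rm Mat}_n$. Let $Y$ be the space of pencils. By the Cauchy identity and (\ref{eq:kron}), the multiplicity of $S_\lambda(\C^n)\otimes S_\mu(\C^n)\otimes S_\nu(E)$ in $\C[Y]$ is $g(\lambda,\mu,\nu)$. We may therefore identify $M(\lambda,\mu)$ with the space of $f\in\C[Y]$ such that
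\begin{equation}\label{eq:hw}
f(\ell sXtu)=s^\lambda t^\mu f(X)
\end{equation}
for all diagonal $s,t$, lower unitriangular $\ell$ and upper unitriangular $u$.

We use the following theorem of Kostant.

\begin{thm}[\cite{Ko}]\label{kostant}
The scheme-theoretic fibres of the characteristic polynomial map on $\gl_n$ are reduced and irreducible. For a finite-dimensional $SL_n$-module $W$, the $\C[\gl_n]^{SL_n}$-module $\Hom_{SL_n}(W,\C[\gl_n])$ is free of rank $\dim W_0$.
\end{thm}

\subsection{The Kirillov--Reshetikhin formula}
For a partition $\eta$ and $j\geq 1$, let $r_j(\eta)$ be the number of parts equal to $j$, and put $Q_j(\eta)=\sum_i\min(j,\eta_i)$.

\begin{thm}[\cite{Ki1,KR,KSS}]\label{KR}
Let $T=\bigotimes_{i}V(s_i\omega_{k_i})$ be a finite tensor product, with $1\leq k_i<n$. The multiplicity of $V(\mu)$ in $T$ is
\[
\sum_{\eta}\ \prod_{k=1}^{n-1}\prod_{j\geq 1}\binom{\Pi^{(k)}_j+r_j(\eta^{(k)})}{r_j(\eta^{(k)})},
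\]
where
\[
\Pi^{(k)}_j=\sum_{i:\,k_i=k}\min(j,s_i)+Q_j(\eta^{(k-1)})-2Q_j(\eta^{(k)})+Q_j(\eta^{(k+1)}).
\]
The sum runs over the tuples of partitions $\eta=(\eta^{(1)},\ldots,\eta^{(n-1)})$ such that $\sum_k|\eta^{(k)}|\alpha_k=\sum_is_i\omega_{k_i}-\mu$ as weights of $SL_n$ and $\Pi^{(k)}_j\geq 0$ for all $k,j$. Here $\eta^{(0)}=\eta^{(n)}=\emptyset$.
\end{thm}

\subsection{O'Hara's identity}
For $P\geq 0$ and a partition $\gamma$, put $P_j(\gamma)=j(P+2)-2Q_j(\gamma)$.

\begin{thm}[\cite{O,Z}]\label{KOH}
For $P\geq 0$ and $r\geq 1$, we have
\[
\qb{P+r}{r}=\sum_{\gamma}\ \prod_{j:\,r_j(\gamma)>0}\qb{P_j(\gamma)+r_j(\gamma)}{r_j(\gamma)},
\]
where $\gamma$ runs over the partitions of $r$ such that $P_j(\gamma)\geq 0$ for every part $j$ of $\gamma$.
\end{thm}

The powers of $q$ in the usual form of this identity are absent here because the Gaussian polynomials are centred.

\section{A fermionic model for the multiplicity spaces}\label{sec:model}

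\subsection{Configurations}
Let $\lambda,\mu$ be partitions of $d$ with at most $n$ rows. For $1\leq k\leq n$, put
\[
h_k=\tfrac12\big(\lambda_k-\lambda_{k+1}+\mu_k-\mu_{k+1}\big),\qquad M_k=\sum_{i\leq k}(\lambda_i-\mu_i).
\]

\begin{df}{\rm
A \emph{configuration of type $(\lambda,\mu)$} is an array of integers $m=(m_{k,a})_{1\leq a\leq k\leq n}$ such that
\begin{itemize}
\item[(1)] $m_{k,1}\geq\cdots\geq m_{k,k}$ and $\sum_am_{k,a}=M_k$ for each $k$,
\item[(2)] $m_{n,a}=0$ for all $a$.
\end{itemize}
Let $r_k(t)$ be the number of entries equal to $t$ in the $k$-th row, and put
\begin{equation}\label{eq:vac}
P_k(t)=h_k+\sum_b|t-m_{k,b}|-\frac12\sum_b|t-m_{k-1,b}|-\frac12\sum_b|t-m_{k+1,b}|,
\end{equation}
where the rows $0$ and $n+1$ are empty. We call $m$ \emph{admissible} if $P_k(m_{k,a})\geq 0$ for all $k$ and $a$.}
\end{df}

For $k=n$ only the value at $t=0$ is used. It is the integer
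\[
P_n(0)=h_n-\tfrac12\sum_b|m_{n-1,b}|=\lambda_n-\sum_b\max(-m_{n-1,b},0).
\]

\begin{lem}\label{vacancy}
Let $m$ be a configuration, and let $k<n$. Then
\begin{equation}\label{eq:vac2}
\begin{split}
P_k(t)=\lambda_k-\lambda_{k+1}&+\sum_b\min(t,m_{k-1,b})\\
&-2\sum_b\min(t,m_{k,b})+\sum_b\min(t,m_{k+1,b}).
\end{split}
\end{equation}
If $P_k(m_{k,a})\geq 0$ for all $a$, then $P_k(t)\geq 0$ for all $t$.
\end{lem}
\pf The formula follows from $\min(t,c)=\frac12(t+c-|t-c|)$ and
\[
2M_k-M_{k-1}-M_{k+1}=(\lambda_k-\lambda_{k+1})-(\mu_k-\mu_{k+1}),
\]
where $M_0=0$. It shows that $P_k(t)=\lambda_k-\lambda_{k+1}\geq 0$ for $t\ll 0$, and that $P_k(t)=\mu_k-\mu_{k+1}\geq 0$ for $t\gg0$. The function $P_k$ is concave on each interval that has no $m_{k,a}$ in its interior. This gives the second assertion. \qed

\subsection{The main theorem}
The following theorem is proved in Section \ref{sec:proof}.

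\begin{thm}\label{main}
For all partitions $\lambda,\mu$ of $d$ with at most $n$ rows, there is an isomorphism of $SL(E)$-modules
\[
M(\lambda,\mu)\simeq\bigoplus_{m}\ \bigotimes_{k=1}^n\ \bigotimes_{t:\,r_k(t)>0}S^{r_k(t)}\big(S^{P_k(t)}E\big),
\]
where $m$ runs over the admissible configurations of type $(\lambda,\mu)$. Equivalently,
\[
(s_\lambda*s_\mu)(q,q^{-1})=\sum_m\ \prod_{k=1}^n\ \prod_{t:\,r_k(t)>0}\qb{P_k(t)+r_k(t)}{r_k(t)}.
\]
\end{thm}

\begin{ex}{\rm
Let $n=3$ and $\lambda=\mu=(3,2,1)$. The configurations have rows $(0)$, $(a,-a)$, $(0,0,0)$ with $a\geq 0$, and
\[
P_1(0)=1-a,\qquad P_2(\pm a)=1,\qquad P_3(0)=1-a.
\]
Only $a=0$ and $a=1$ are admissible. Hence
\begin{align*}
M(\lambda,\lambda)&\simeq\big(E\otimes S^2E\otimes S^3E\big)\oplus\big(E\otimes E\big)\\
&\simeq S^6E\oplus(S^4E)^{\oplus2}\oplus(S^2E)^{\oplus3}\oplus\C^{\oplus2}.
\end{align*}
So $g(\lambda,\lambda,\nu)=1,2,3,2$ for $\nu=(6),(5,1),(4,2),(3,3)$, respectively.}
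\end{ex}

\begin{ex}{\rm
Let $n=4$ and $\lambda=\mu=(2,1,1,1)$. There are two admissible configurations. The zero array contributes $E\otimes S^4E$. The array with rows $(0)$, $(1,-1)$, $(1,0,-1)$, $(0,0,0,0)$ has $P_3(0)=1$ and all other $P_k(m_{k,a})$ equal to $0$, so it contributes $E$. Thus $M(\lambda,\lambda)\simeq S^5E\oplus S^3E\oplus E$. Since conjugating both partitions leaves their internal product unchanged, this agrees with
\[
s_{(4,1)}*s_{(4,1)}=s_{(5)}+s_{(4,1)}+s_{(3,2)}+s_{(3,1,1)}.
\]}
\end{ex}

\section{Decomposition rule}\label{sec:rule}

\subsection{Kronecker coefficients}
\begin{df}{\rm
For $P\geq0$ and $r\geq1$, a \emph{tree of type $(P,r)$} is defined recursively as follows.
\begin{itemize}
\item[(1)] If $r=1$, it is a single leaf with label $P$.
\item[(2)] If $r\geq2$, it consists of a partition $\gamma$ of $r$ with $P_j(\gamma)\geq0$ for every part $j$, together with one tree of type $(P_j(\gamma),r_j(\gamma))$ for each distinct part $j$.
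\end{itemize}}
\end{df}

The recursion stops. Indeed, $r_j(\gamma)<r$ unless $\gamma=(1^r)$, and in that case $P_1(\gamma)=P+2-2r<P$. We order the subtrees by $j$, which orders the leaves. By Theorem \ref{KOH} and induction,
\begin{equation}\label{eq:tree}
S^r(S^PE)\simeq\bigoplus_{\text{trees of type }(P,r)}\ \bigotimes_{\text{leaves}}S^{b}E,
\end{equation}
where $b$ denotes the label of the leaf.

\begin{df}{\rm
Let $\nu=(\nu_1,\nu_2)$ be a partition of $d$. Let $\mathbf{K}(\lambda,\mu,\nu)$ be the set of triples $(m,\mathbf{t},\mathbf{c})$ such that
\begin{itemize}
\item[(1)] $m$ is an admissible configuration of type $(\lambda,\mu)$,
\item[(2)] $\mathbf{t}$ consists of one tree of type $(P_k(t),r_k(t))$ for each pair $(k,t)$ with $r_k(t)>0$,
\item[(3)] $\mathbf{c}=(c_0,\ldots,c_s)$ is a sequence of integers with $c_0=0$, $c_s=\nu_1-\nu_2$, and
\[
|c_{i-1}-b_i|\leq c_i\leq c_{i-1}+b_i,\qquad c_i\equiv c_{i-1}+b_i\pmod 2
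\]
for $1\leq i\leq s$.
\end{itemize}
Here $b_1,\ldots,b_s$ are the labels of all the leaves of $\mathbf{t}$, with the pairs $(k,t)$ taken in lexicographic order.}
\end{df}

\begin{thm}\label{rule}
Let $\lambda,\mu,\nu$ be partitions of $d$. If $\nu$ has at most two rows, then
\[
g(\lambda,\mu,\nu)=\big|\mathbf{K}(\lambda,\mu,\nu)\big|.
\]
If $\nu$ has at most two columns, then $g(\lambda,\mu,\nu)=|\mathbf{K}(\lambda,\mu',\nu')|$.
\end{thm}
\pf By Theorem \ref{main} and (\ref{eq:tree}), $M(\lambda,\mu)$ is the direct sum of the modules $S^{b_1}E\otimes\cdots\otimes S^{b_s}E$ over all pairs $(m,\mathbf{t})$. By the Clebsch--Gordan rule, the multiplicity of $S^{\nu_1-\nu_2}E$ in such a module is the number of sequences $\mathbf{c}$. The second assertion follows from $g(\lambda,\mu,\nu)=g(\lambda,\mu',\nu')$. \qed

\begin{cor}
On triples in which one partition has at most two rows or at most two columns, given in unary, the function $g$ is in $\#{\rm P}$.
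\end{cor}
\pf Since $g$ is symmetric, we may assume that the special partition is $\nu$. Take $n=\max(2,d)$. It suffices to show that the elements of $\mathbf{K}(\lambda,\mu,\nu)$ have size polynomial in $d$, since the defining conditions can then be checked in polynomial time.

Let $m$ be admissible, and put $a_k=\sum_b|m_{k,b}|$, so that $a_0=a_n=a_{n+1}=0$. By Lemma \ref{vacancy}, $P_k(0)\geq 0$ for all $k$. This says that $a_{k-1}-2a_k+a_{k+1}\leq 2h_k$. Hence $a_k\leq2\sum_{j>k}(j-k)h_j\leq2d$, and the numbers $P_k(m_{k,a})$ are polynomially bounded.

For a partition $\gamma$ of $r$ we have
\[
\sum_jP_j(\gamma)r_j(\gamma)=r(P+2)-2\sum_{i,i'}\min(\gamma_i,\gamma_{i'})\leq Pr.
\]
So the product $Pr$ does not increase along a branch of a tree. A tree of type $(P,r)$ therefore has at most $r$ leaves, labels at most $Pr$, and depth at most $r(Pr+1)$. \qed

\subsection{Branching rule and superization}
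The identity (\ref{eq:kron}) remains valid when $V$ is a superspace. If $V=\C^{a|b}$, then each $S_\mu(V)$ is zero or an irreducible $\gl(a|b)$-module \cite{BR}. Theorem \ref{rule} thus gives the following rule, which for $b=0$ is the branching rule from $GL_{2a}$ to $GL_2\times GL_a$.

\begin{cor}
For $V=\C^{a|b}$ and any partition $\lambda$, the restriction of the $\gl(2a|2b)$-module $S_\lambda(E\otimes V)$ to $\gl(2)\oplus\gl(a|b)$ is
\[
\bigoplus_{\mu,\nu}\big(S_\nu(E)\otimes S_\mu(V)\big)^{\oplus|\mathbf{K}(\lambda,\mu,\nu)|},
\]
where $\mu$ and $\nu$ run over the partitions of $|\lambda|$ such that $\nu$ has at most two rows.
\end{cor}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $I=\{\,(k,a)\,|\,1\leq a\leq k\leq n-1\,\}$. We regard $m\in\Z^I$ as a triangular array by adding a zero $n$-th row, and we define $P_k$ by (\ref{eq:vac}) even when the rows of $m$ are not decreasing. Put $\|m\|^2=\sum m_{k,a}^2$. For an integer $c$, put $c^\pm=\max(\pm c,0)$.

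\subsection{Gelfand--Tsetlin coordinates on matrices}
For a pencil $X$, we use the following minors of $X(z)$.
\begin{itemize}
\item[$\cdot$] $\Delta_k(z)$ has rows and columns $1,\ldots,k$, and $\Delta_0=1$.
\item[$\cdot$] $B_k(z)$ has rows $1,\ldots,k$ and columns $1,\ldots,k-1,k+1$.
\item[$\cdot$] $C_k(z)$ has rows $1,\ldots,k-1,k+1$ and columns $1,\ldots,k$.
\end{itemize}
By the Desnanot--Jacobi identity,
\begin{equation}\label{eq:DJ}
B_kC_k\equiv-\Delta_{k-1}\Delta_{k+1}\pmod{\Delta_k}\qquad(1\leq k<n).
\end{equation}
The substitution $X\mapsto\ell Xu$, with $\ell,u$ as in (\ref{eq:hw}), fixes each $\Delta_k$. It changes $B_k$ and $C_k$ only by multiples of $\Delta_k$.

In this subsection we identify $x\in\gl_n$ with the pencil $z_1-z_2x$, and we set $(z_1,z_2)=(z,1)$. Let $x_k$ be the upper left $k\times k$ corner of $x$, so that $\Delta_k(z)=\det(z-x_k)$.

Let $w\in\C^I$, and let $\delta$ be a monic polynomial of degree $n$. Denote by $Y(w,\delta)$ the set of $x$ such that
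\[
\Delta_k(z)=\prod_a(z-w_{k,a})\quad(k<n),\qquad\Delta_n=\delta.
\]
On this set, put $v^+_{k,a}=B_k(w_{k,a})$ and $v^-_{k,a}=C_k(w_{k,a})$. We call $(w,\delta)$ \emph{generic} if, for each $k<n$, the roots of $\Delta_k$ are simple and are not roots of $\Delta_{k+1}$. In that case all $v^\pm_{k,a}$ are nonzero by (\ref{eq:DJ}).

Let $H=H(w,\delta)$ be the matrix of multiplication by $z$ on $\C[z]/(\delta)$ in the basis $\Delta_0,\ldots,\Delta_{n-1}$. It is an upper Hessenberg matrix with subdiagonal entries $1$, and its entries are polynomials in $(w,\delta)$. Its corner $H_k$ is the matrix of multiplication by $z$ on $\C[z]/(\Delta_k)$. So $H$ and its transpose $H'$ belong to $Y(w,\delta)$. For $H$ we have $C_k=-\Delta_{k-1}$. By (\ref{eq:DJ}) for generic $(w,\delta)$, and then by continuity,
\begin{equation}\label{eq:hess}
\begin{aligned}
v^+_{k,a}(H)&=v^-_{k,a}(H')=\Delta_{k+1}(w_{k,a}),\\
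v^-_{k,a}(H)&=v^+_{k,a}(H')=-\Delta_{k-1}(w_{k,a}).
\end{aligned}
\end{equation}

Let $\gamma=(\gamma_1,\ldots,\gamma_{n-1})$ be polynomials with $\deg\gamma_k<k$, such that all the values $y_{k,a}=\gamma_k(w_{k,a})$ are nonzero. For $x\in Y(w,\delta)$, define $\gamma\cdot x$ by conjugating successively, for $k=1,\ldots,n-1$, by the block matrix ${\rm diag}(\gamma_k(x_k),1_{n-k})$. At each step, $x_k$ is the corner of the current matrix.

\begin{lem}\label{coordinates}\mbox{}
\begin{itemize}
\item[(1)] We have $\gamma\cdot x\in Y(w,\delta)$ and $v^\pm_{k,a}(\gamma\cdot x)=y_{k,a}^{\pm1}v^\pm_{k,a}(x)$.
\item[(2)] The entries of $\gamma\cdot H$ and $\gamma\cdot H'$ are polynomials in $w$, $\delta$, the coefficients of $\gamma$, and the $y_{k,a}^{-1}$.
\item[(3)] If $(w,\delta)$ is generic, then $(v^+_{k,a}):Y(w,\delta)\rightarrow(\C^\times)^I$ is a bijection. Every point of $Y(w,\delta)$ is then of the form $\gamma\cdot H$, and also of the form $\gamma\cdot H'$.
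\end{itemize}
\end{lem}
\pf (1) The $k$-th conjugation fixes $x_k$. It also fixes every minor of $z-x$ whose row set and column set both contain $1,\ldots,k$. Hence it fixes all $\Delta_j$, and it fixes $B_j$ and $C_j$ for $j\neq k$.

Let $b$ be the column of the first $k$ entries of column $k+1$ of $x$. By Cramer's rule,
\begin{equation}\label{eq:cramer}
B_k(z)=-\big(\text{last row of }{\rm adj}(z-x_k)\big)\cdot b .
\end{equation}
At $z=w_{k,a}$, the rows of the adjugate are killed by right multiplication by $w_{k,a}-x_k$. The conjugation replaces $b$ by $\gamma_k(x_k)b$, so it multiplies $v^+_{k,a}$ by $y_{k,a}$. The argument for $v^-_{k,a}$ is the same.

(2) This holds because $\det\gamma_k(x_k)=\prod_ay_{k,a}$.

(3) By interpolation, $y$ is an arbitrary point of $(\C^\times)^I$. By (1), it therefore suffices to prove injectivity. Suppose that $x_k$ and the values $v^+_{k,a}$ are known. The last rows of ${\rm adj}(w_{k,a}-x_k)$ for $1\leq a\leq k$ are nonzero, because their last entries are $\Delta_{k-1}(w_{k,a})$. They are left eigenvectors of $x_k$ with distinct eigenvalues, so they form a basis. Thus (\ref{eq:cramer}) determines $b$.

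By (\ref{eq:DJ}) the values $v^-_{k,a}$ are also known, and they determine the first $k$ entries of row $k+1$ in the same way. The remaining entry of $x_{k+1}$ is determined by the trace. The claim follows by induction on $k$. \qed

\subsection{Expansion of a highest weight vector}
Let $\Sigma$ be the space of binary forms of degree $n$ on $E$. We use $\delta$ both for a point of $\Sigma$ and for its list of coefficients. Let $\Omega\subset E^I\times\Sigma$ be the open set of $(p,\delta)$ at which
\[
[p_{k,a},p_{k,b}]\ \ (a\neq b),\qquad[p_{k,a},p_{k+1,b}],\qquad\delta(p_{n-1,a})
\]
are all nonzero. Let $\cZ$ be the set of pairs $(X,p)$ such that $(p,\det X)\in\Omega$ and $\Delta_k(z)=\prod_a[z,p_{k,a}]$ for $k<n$. On $\cZ$, put
\[
v^+_{k,a}=B_k(p_{k,a}),\qquad v^-_{k,a}=C_k(p_{k,a}),\qquad
v^m=\prod_{(k,a)\in I}(v^+_{k,a})^{m_{k,a}^+}(v^-_{k,a})^{m_{k,a}^-}.
\]
These functions are invariant under $SL(E)$ and under $X\mapsto\ell Xu$.

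\begin{prop}\label{expansion}
For $f\in M(\lambda,\mu)$, there are unique regular functions $g_m$ $(m\in\Z^I)$ on $\Omega$, almost all zero, such that
\[
f(X)=\sum_mg_m(p,\det X)\,v^m(X,p)\qquad\text{on }\cZ.
\]
They have the following properties.
\begin{itemize}
\item[(1)] The map $f\mapsto g_m$ commutes with $SL(E)$. Permuting the $p_{k,a}$ within a row permutes the $g_m$ accordingly.
\item[(2)] Each $g_m$ belongs to $\C(p)[\delta]$.
\item[(3)] If $g_m\neq0$, then $\sum_am_{k,a}=M_k$ for all $k$. Moreover, $g_m$ is homogeneous of degree $P_n(0)$ in $\delta$, and homogeneous of degree
\[
h_k-k|m_{k,a}|-\frac12\sum_b|m_{k-1,b}|-\frac12\sum_b|m_{k+1,b}|
\]
in $p_{k,a}$.
\end{itemize}
\end{prop}
\pf Choose a basis $e_1,e_2$ of $E$ with $[e_1,e_2]=1$. Consider the chart of $\Omega$ on which $\delta(e_1)$ and all $c_{k,a}=[e_1,p_{k,a}]$ are nonzero. These charts cover $\Omega$ as the basis varies. Write $p_{k,a}=c_{k,a}(w_{k,a}e_1+e_2)$.

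Over the chart, the corner minors of $X(e_1)$ are nonzero. Hence
\[
X=\ell s(z_1-z_2x)u
\]
for unique $\ell,s,u$ as in (\ref{eq:hw}) and a unique matrix $x$. We have $x\in Y(w,\bar\delta)$, where $\bar\delta=\delta/\delta(e_1)$ and $(w,\bar\delta)$ is generic. The entries of $s$ are Laurent monomials in $\delta(e_1)$ and the $c_{k,a}$. So $f(X)$ and $v^m(X,p)$ differ from $f(x)$ and $v^m(x)$ by such monomials, and it suffices to expand $f(x)$.

Let $\mathsf{V}=\prod_k\prod_{a<b}(w_{k,a}-w_{k,b})$. The coefficients of $\gamma$ lie in $\C[w,\mathsf{V}^{-1}][y]$. By Lemma \ref{coordinates}(2), we get finite expansions
\begin{equation}\label{eq:phi}
f(\gamma\cdot H)=\sum_m\varphi_m\,y^m,\qquad f(\gamma\cdot H')=\sum_m\varphi'_m\,y^m,
\end{equation}
where $y^m=\prod y_{k,a}^{m_{k,a}}$ and $\varphi_m,\varphi'_m\in\C[w,\bar\delta,\mathsf{V}^{-1}]$. Since $v^m(\gamma\cdot x)=y^mv^m(x)$, Lemma \ref{coordinates}(3) gives $f(x)=\sum_m\bar g_mv^m(x)$ with
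\begin{equation}\label{eq:two}
\bar g_m=\frac{\varphi_m}{v^m(H)}=\frac{\varphi'_m}{v^m(H')}.
\end{equation}
The coefficients are unique at each point of the chart, because the functions $y^m$ are linearly independent. Hence the expansions on different charts glue. Uniqueness also gives (1).

(2) By (\ref{eq:hess}), the factors of $v^m(H)$ that involve $\bar\delta$ are the $\bar\delta(w_{n-1,a})$ with $m_{n-1,a}>0$. Those of $v^m(H')$ are the $\bar\delta(w_{n-1,a})$ with $m_{n-1,a}<0$. So the two denominators in (\ref{eq:two}) are coprime in $\C(w)[\bar\delta]$. It follows that $\bar g_m\in\C(w)[\bar\delta]$, and hence $g_m\in\C(p)[\delta,\delta(e_1)^{-1}]$. As $e_1$ is arbitrary, (2) follows.

(3) Consider the torus of triples $(s,t,\xi)$, where $s,t$ are diagonal, $\xi\in(\C^\times)^I$, and $\prod_a\xi_{k,a}=\omega_k(st)$ for $k<n$. It acts on $\cZ$ by $X\mapsto sXt$ and $p_{k,a}\mapsto\xi_{k,a}p_{k,a}$.

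We write its rational characters additively. Let $\epsilon_{k,a}$ be the character $\xi_{k,a}$, and put $\epsilon_k=(\omega_k,\omega_k)$ and $\beta_k=\frac12(\alpha_k,-\alpha_k)$. Then $\epsilon_k=\sum_a\epsilon_{k,a}$ for $k<n$, and $\epsilon_n$ is the weight of $\delta$. The characters $\epsilon_{k,a}$, $\epsilon_n$ and $\beta_k$ are linearly independent. The weights of $f$ and $v^\pm_{k,a}$ are
\[
\sum_{k\leq n}h_k\epsilon_k+\sum_{k<n}M_k\beta_k\qquad\text{and}\qquad k\epsilon_{k,a}+\tfrac12(\epsilon_{k-1}+\epsilon_{k+1})\pm\beta_k,
\]
respectively. By uniqueness, each term $g_mv^m$ has the same weight as $f$. The weight of $g_m$ involves only the $\epsilon_{k,a}$ and $\epsilon_n$. Comparing coefficients gives (3). \qed

\subsection{Leading coefficients}
For integers $c,c'$, put
\[
o(c,c')=\min\big(c^++c'^-,\,c^-+c'^+\big)=\tfrac12\big(|c|+|c'|-|c-c'|\big).
\]
With $g_m$ as in Proposition \ref{expansion}, define
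\[
G_m=g_m\cdot\prod_{k<n}\prod_{a<b}[p_{k,a},p_{k,b}]^{|m_{k,a}-m_{k,b}|}\cdot\prod_{k<n-1}\prod_{a,b}[p_{k,a},p_{k+1,b}]^{o(m_{k,a},m_{k+1,b})}.
\]
The rows $k-1$ and $k+1$ have $2k$ entries in total, and $o(c,0)=0$. So Proposition \ref{expansion}(3) gives the following:
\begin{equation}\label{eq:degree}
G_m\text{ is homogeneous of degree }P_k(m_{k,a})\text{ in }p_{k,a}.
\end{equation}

For a configuration $m$, let $E_m$ be the space of polynomials in $p$ which have the degrees (\ref{eq:degree}) and are symmetric under the permutations within rows that fix $m$. Then
\[
E_m\simeq\bigotimes_{k<n}\ \bigotimes_{t:\,r_k(t)>0}S^{r_k(t)}\big(S^{P_k(t)}E\big).
\]

We now let the power of the determinant vary. Put
\[
\bN=\bigoplus_{i\in\Z}M\big(\lambda+(i^n),\mu+(i^n)\big),
\]
where a summand is zero unless both of its arguments are partitions. This is the space of highest weight vectors of weight $(\lambda,\mu)$ for $SL_n\times SL_n$ in $\C[Y]$. It is a graded module over $\C[\Sigma]$ through the map $\det:Y\rightarrow\Sigma$. The shift by $(i^n)$ adds $i$ to $P_n(0)$, and it changes neither the set of configurations nor the spaces $E_m$. The maps $f\mapsto g_m$ and $f\mapsto G_m$ extend to $\C[\Sigma]$-linear maps $\bN\rightarrow\C(p)\otimes\C[\Sigma]$.

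\begin{prop}\label{leading}
Let $f\in\bN$, and fix a nonzero $\delta\in\Sigma$. Let $m$ be a configuration such that $g_{m'}(\,\cdot\,,\delta)=0$ whenever $\|m'\|>\|m\|$. Then $G_m(\,\cdot\,,\delta)\in E_m$.
\end{prop}
\pf The degrees are given by (\ref{eq:degree}). The symmetry follows from Proposition \ref{expansion}(1), since the product of brackets is invariant under the permutations that fix $m$. It remains to show that $G_m(\,\cdot\,,\delta)$ is a polynomial.

Multiplying the homogeneous components of $f$ by powers of a linear form on $\Sigma$ with value $1$ at $\delta$, we may assume that $f$ is homogeneous. Choose a chart with $\delta(e_1)\neq0$, and specialize (\ref{eq:phi}) and (\ref{eq:two}) at $\bar\delta$. Put
\[
\mathsf{V}_m=\prod_k\prod_{a<b}(w_{k,a}-w_{k,b})^{|m_{k,a}-m_{k,b}|}.
\]

\textsc{Step 1.} We claim that $\mathsf{V}_m\varphi_m$ and $\mathsf{V}_m\varphi'_m$ are polynomials in $w$. The two proofs are the same, so we treat $\varphi_m$.

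Its only possible poles are along $\varepsilon=w_{k,b}-w_{k,a}=0$ with $a\neq b$. Interchanging $a$ and $b$ if necessary, we may assume that $j_0=m_{k,a}\leq j_1=m_{k,b}$. Let $\mathsf{O}$ be the localization of $\C[w]$ at the prime $(\varepsilon)$. Let $y'$ denote the variables $y$ other than $y_{k,b}$, and define $\tau$ by
\[
y_{k,b}=y_{k,a}(1+\varepsilon\tau).
\]
Then $y_{k,a}\tau$ is the divided difference of $\gamma_k$ at $w_{k,a}$ and $w_{k,b}$. By Newton's interpolation formula, the coefficients of $\gamma$ lie in $\mathsf{O}[y',\tau]$. So Lemma \ref{coordinates}(2) gives
\[
f(\gamma\cdot H)\in\mathsf{O}\big[y'^{\pm1},\tau,(1+\varepsilon\tau)^{-1}\big].
\]

Let $m(j)$ be obtained from $m$ by replacing $(m_{k,a},m_{k,b})$ with $(j_0+j_1-j,\,j)$. The terms of (\ref{eq:phi}) that have the same monomial in $y'$ as the term $m$ are those indexed by the $m(j)$. Hence
\[
\psi=\sum_j\varphi_{m(j)}(1+\varepsilon\tau)^j\in\mathsf{O}\big[\tau,(1+\varepsilon\tau)^{-1}\big].
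\]
If $j<j_0$ or $j>j_1$, then $\|m(j)\|>\|m\|$, and so $\varphi_{m(j)}=0$. Therefore $(1+\varepsilon\tau)^{-j_0}\psi$ is a polynomial in $\tau$ of degree at most $j_1-j_0$. Since $1+\varepsilon\tau$ is primitive, Gauss's lemma shows that its coefficients lie in $\mathsf{O}$. The coefficient of $\tau^{j_1-j_0}$ is $\varepsilon^{j_1-j_0}\varphi_m$. This proves the claim.

\textsc{Step 2.} By Step 1 and (\ref{eq:two}), the product of $\mathsf{V}_m\bar g_m$ with either of $v^m(H)$ and $v^m(H')$ is a polynomial in $w$. The same is then true of its product with their greatest common divisor.

We read off this divisor from (\ref{eq:hess}). Let $c=m_{k,a}$ and $c'=m_{k+1,b}$, where $k<n-1$. The factor $w_{k,a}-w_{k+1,b}$ has exponent $c^++c'^-$ in $v^m(H)$, and exponent $c^-+c'^+$ in $v^m(H')$. Each polynomial $\bar\delta(w_{n-1,a})$ occurs in at most one of the two products, and there are no other factors. So the greatest common divisor is
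\[
\prod_{k<n-1}\prod_{a,b}(w_{k,a}-w_{k+1,b})^{o(m_{k,a},m_{k+1,b})}.
\]
Thus $G_m(\,\cdot\,,\delta)$ is a polynomial in $w$ times a Laurent monomial in the $c_{k,a}$. Its poles therefore lie on the divisors $[e_1,p_{k,a}]=0$. Since $e_1$ may be any vector with $\delta(e_1)\neq0$, it has no poles. \qed

\subsection{Fibres of the determinant}
Let $\Sigma^\circ=\Sigma\setminus\{0\}$, and let $\cN$ be the sheaf on $\Sigma^\circ$ defined by $\bN$. Put $Y_\delta=\{\,X\,|\,\det X=\delta\,\}$.

\begin{lem}\label{bundle}
The sheaf $\cN$ is a vector bundle of rank $D(\lambda,\mu)$, and $H^0(\Sigma^\circ,\cN)=\bN$. An element of the fibre $\cN_\delta$ is zero if all of its coefficients $g_m(\,\cdot\,,\delta)$ vanish.
\end{lem}
\pf Over the open set $\delta(e_1)\neq0$, write $X=A(z_1-z_2x)$ with $(A,x)\in GL_n\times\gl_n$. By the Peter--Weyl theorem, the localization of $\bN$ on this set is
\[
\C[(\det A)^{\pm1}]\otimes\Hom_{SL_n}\big(V(\lambda)^*\otimes V(\mu),\C[\gl_n]\big).
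\]
By Theorem \ref{kostant}, it is free of rank $D(\lambda,\mu)$. The locus where $\det X$ vanishes identically has codimension at least $2$ in $Y$, because $\det X(e_1)$ and $\det X(e_2)$ are coprime. Regular functions extend across this locus, so $H^0(\Sigma^\circ,\cN)=\bN$.

The scheme-theoretic fibre $Y_\delta$ is the product of a coset of $SL_n$ and a fibre of the characteristic polynomial map. It is reduced and irreducible by Theorem \ref{kostant}. Since $SL_n\times SL_n$ is reductive, $\cN_\delta$ is a subspace of $\C[Y_\delta]$. The pencils that occur in $\cZ$ form an open subset of $Y_\delta$, which is nonempty by Lemma \ref{coordinates}. The last assertion follows. \qed\vskip 2mm

For $r\in\Z$, let $\cN_{\delta,r}\subset\cN_\delta$ be the subspace on which $g_m(\,\cdot\,,\delta)=0$ for all $m$ with $\|m\|^2>r$. Let $E(r)$ be the direct sum of the $E_m$ over the configurations with $\|m\|^2=r$. By Lemma \ref{bundle}, $\cN_{\delta,-1}=0$.

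By Proposition \ref{expansion}(1) and (3), the coefficients $g_m$ indexed by configurations determine all the others. So Proposition \ref{leading} gives an injection
\begin{equation}\label{eq:inj}
(G_m)_{\|m\|^2=r}:\ \cN_{\delta,r}/\cN_{\delta,r-1}\hookrightarrow E(r).
\end{equation}
Let $F(\lambda,\mu)=\sum_m\dim E_m$, where the sum runs over all configurations of type $(\lambda,\mu)$ and may a priori be infinite. Summing (\ref{eq:inj}) over $r$, we obtain
\begin{equation}\label{eq:ineq}
D(\lambda,\mu)\leq F(\lambda,\mu).
\end{equation}
Both sides depend only on the $SL_n$-weights $\lambda$ and $\mu$.

\begin{prop}\label{count}
We have $F(\lambda,\mu)=D(\lambda,\mu)$. Consequently (\ref{eq:inj}) is an isomorphism for all $r$ and all $\delta\neq0$.
\end{prop}
\pf Let $T=\bigotimes_{k<n}V(\omega_k)^{\otimes(\lambda_k-\lambda_{k+1})}$, and let $t_\kappa$ be the multiplicity of $V(\kappa)$ in $T$. Then $t_\lambda=1$. For $L\geq1$, put $T_L=T\otimes V(L\omega_{n-1})^{\otimes n}$. We bound the multiplicity of $V(\mu)$ in $T_L$ from both sides.

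By Pieri's rule, $V(\tau)$ occurs in $V(L\omega_{n-1})^{\otimes n}$ at most $\dim V(\tau)_0$ times. Hence
\begin{equation}\label{eq:upper}
\begin{split}
[T_L:V(\mu)]&\leq\sum_\kappa t_\kappa\sum_\tau\dim V(\tau)_0\,\big[V(\kappa)^*\otimes V(\mu):V(\tau)\big]\\
&=\sum_\kappa t_\kappa D(\kappa,\mu).
\end{split}
\end{equation}

For the lower bound, take any finite set of triples $(\kappa,\eta,m)$ of the following kind. The tuple $\eta$ occurs in the sum of Theorem \ref{KR} for $[T:V(\kappa)]$, and $m$ is a configuration of type $(\kappa,\mu)$ with $E_m\neq0$. Choose $J\geq1$ at least as large as all parts of all these $\eta$. Then choose $L$ so large that $L+m_{k,a}>J$ for all these $m$ and all $1\leq a\leq k\leq n$. For $k<n$, put
\[
\zeta^{(k)}=(L+m_{k,1},\ldots,L+m_{k,k})\cup\eta^{(k)}.
\]
Distinct triples give distinct tuples $\zeta$. Since $\sum_{k<n}k\alpha_k=n\omega_{n-1}$ for $SL_n$, the tuple $\zeta$ satisfies the weight condition of Theorem \ref{KR} for $[T_L:V(\mu)]$.

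We compute the numbers $\Pi^{(k)}_j$ for $\zeta$. The $n$ factors $V(L\omega_{n-1})$ play the role of the row $(L+m_{n,a})_a$.
\begin{itemize}
\item[$\cdot$] For $j\leq J$, the long parts contribute $j\big((k-1)-2k+(k+1)\big)=0$. So $\Pi^{(k)}_j$ is the same as for $\eta$.
\item[$\cdot$] For $j>J$, the factors of $T$ and the parts of $\eta$ together contribute $\kappa_k-\kappa_{k+1}$. So $\Pi^{(k)}_j=P_k(j-L)$ by (\ref{eq:vac2}), and this is nonnegative by Lemma \ref{vacancy}.
\end{itemize}
Thus $\zeta$ occurs in the sum for $[T_L:V(\mu)]$, and its term equals the term of $\eta$ multiplied by $\dim E_m$.

The finite set of triples was arbitrary, and the bound (\ref{eq:upper}) does not depend on $L$. Therefore
\[
\sum_\kappa t_\kappa F(\kappa,\mu)\leq\sum_\kappa t_\kappa D(\kappa,\mu).
\]
By (\ref{eq:ineq}), applied to each $\kappa$, equality must hold term by term. The term $\kappa=\lambda$ gives the proposition. \qed

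\subsection{Proof of Theorem \ref{main}}
Locally on $\Sigma^\circ$, the bundle $\cN$ is finitely generated. So only finitely many of the maps $g_m$ are nonzero there, and they take values in $W\otimes\cO$ for some finite-dimensional subspace $W\subset\C(p)$. Thus $(g_m)_{\|m\|^2>r}$ is locally a morphism of vector bundles of finite rank.

The kernel of this morphism on the fibre at $\delta$ is $\cN_{\delta,r}$. By Proposition \ref{count}, its dimension does not depend on $\delta$. Hence the kernel $\cN_r$ is a subbundle of $\cN$ with fibres $\cN_{\delta,r}$. We have $\cN_{-1}=0$, and $\cN_r=\cN$ for large $r$. The isomorphisms (\ref{eq:inj}) now give exact sequences
\[
0\longrightarrow\cN_{r-1}\longrightarrow\cN_r\longrightarrow E(r)\otimes\cO\longrightarrow0 .
\]

Since $\dim\Sigma=n+1\geq3$, we have $H^0(\Sigma^\circ,\cO)=\C[\Sigma]$ and $H^1(\Sigma^\circ,\cO)=0$. By induction, $H^1(\Sigma^\circ,\cN_r)=0$ for all $r$. So these sequences remain exact on global sections. By Lemma \ref{bundle}, $\bN$ therefore has a finite filtration with successive quotients $E(r)\otimes\C[\Sigma]$, and the quotient maps are the $G_m$.

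By Proposition \ref{expansion}, the filtration is graded and the maps $G_m$ commute with $SL(E)$. Moreover, $G_m$ sends $M(\lambda+(i^n),\mu+(i^n))$ to polynomials of degree $P_n(0)+i$ in $\delta$. Taking the part with $i=0$ and using complete reducibility, we obtain
\[
M(\lambda,\mu)\simeq\bigoplus_mE_m\otimes S^{P_n(0)}(S^nE),
\]
where $m$ runs over all configurations of type $(\lambda,\mu)$. A summand is nonzero exactly when $m$ is admissible. Finally, $r_n(0)=n$ and $S^{P_n(0)}(S^nE)\simeq S^n(S^{P_n(0)}E)$. This proves Theorem \ref{main}. \qed

\end{document}
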